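\documentclass[a4paper,10pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\wt}{\widetilde}

\begin{document}
\title{Arnold diffusion for outer billiards:\\ unbounded orbits in dimension four and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Moser asked whether an outer billiard can have unbounded orbits. For a smooth, positively curved table in the plane, KAM theory shows that it cannot. We prove that in all higher dimensions the typical behaviour is the opposite one: the outer billiard about a \emph{generic} smooth, positively curved convex body in $\R^{2n}$, $n\ge2$, has orbits which tend to infinity, as well as oscillatory orbits. There are also real-analytic bodies with such orbits, arbitrarily close to the ball.

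The argument has three stages. First we find an invariant cylinder which reaches infinity and carries an inner map and a scattering map. Next we deform the body so that the reduced Poincar\'e function has highways, and use them to destroy all the barriers at a given distance. Then we join the different distances. We close with a bound on the speed of escape, which is always slower than any power of time.
\end{abstract}

\section{Introduction}

The purpose of this paper is to decide whether smooth outer billiards are stable in dimension greater than two. We identify $\R^{2n}$ with $\C^n$, write $J$ for multiplication by $i$, and use the symplectic form $\omega(u,v)=\langle Ju,v\rangle$. A \emph{body} is a compact convex set $K$ whose boundary is $C^\infty$ and has positive principal curvatures. Bodies are given the $C^\infty$ topology of their support functions, which makes them a Baire space.

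Let $\nu$ be the outer normal of $\partial K$. For each $x\notin K$ there is a unique $m\in\partial K$ such that $m-x$ is a positive multiple of $J\nu(m)$. The \emph{outer billiard map}
\begin{equation}\label{eq:T}
T(x)=2m-x
\end{equation}
is a symplectic diffeomorphism of $\R^{2n}\setminus K$, see \cite{Ta}.

For $n=1$, Moser \cite{Mo73,Mo78} proposed this map as a model for the stability of the solar system and asked whether its orbits are bounded. They are if the table is smooth enough and positively curved, because invariant curves accumulate at infinity \cite{Mo73,Do}. Unbounded orbits were found for tables with corners, by Schwartz for a kite \cite{Sch} and by Dolgopyat and Fayad for the half disc \cite{DF}.

For $n\ge2$ the map was introduced by Tabachnikov \cite{Ta}. Invariant Lagrangian tori no longer separate the space, so the planar proof of stability does not apply. Albers, Chavez Caliz and Tabachnikov \cite{ACT} showed that far from the body $T^2$ is close to a Hamiltonian flow, and that an escaping orbit, if there is one, satisfies $|T^kx|=\mathcal O(\sqrt k)$. To our knowledge, no body with an unbounded orbit was known in any dimension.

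We call the orbit of $x$ \emph{escaping} if $|T^kx|\to\infty$ as $k\to+\infty$, and \emph{oscillatory} if $\liminf|T^kx|<\limsup|T^kx|=\infty$. Our main result answers Moser's question for $n\ge 2$.

\begin{theorem}\label{thm:main}
Let $n\ge2$. For a residual set of bodies in $\R^{2n}$, the map \eqref{eq:T} has escaping orbits and oscillatory orbits. The same is true within the class of centrally symmetric bodies.
\end{theorem}

Neither analyticity nor closeness to an integrable case restores stability.

\begin{theorem}\label{thm:analytic}
Let $n\ge2$, $\rho>1$ and $\varepsilon>0$. There is an even function $Q$, real on $\R^{2n}$, holomorphic and bounded by $\varepsilon$ in the ball of radius $\rho$ of $\C^{2n}$, such that $|v|\,(1+Q(v/|v|))$ is the support function of a body with escaping orbits and oscillatory orbits.
\end{theorem}

\begin{remark}
For the ball $|Tx|=|x|$, so some bodies must be excluded. Both theorems use Baire's theorem, and neither provides an explicit body. We do not claim genericity among all analytic bodies.
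\end{remark}

The mechanism is Arnold diffusion \cite{Ar}, described through the scattering map of Delshams, de la Llave and Seara \cite{DLS00,DLS08}. We start from the picture given by Delshams and Schaefer \cite{DS} for a pendulum coupled to a rotor. To first order, a perturbation moves the scattering map along the level curves of a \emph{reduced Poincar\'e function}. Its nearly vertical level curves, the \emph{highways}, cut across the invariant circles of the inner dynamics. In \cite{DS} the perturbation is given and the highways are computed. Here we prescribe three highways and produce them by deforming the body.

Several other ideas are borrowed. Common invariant circles were identified as the obstruction to drift by Moeckel \cite{Moe} and Le Calvez \cite{LC}. Counting circles by their area is due to Cheng and Yan \cite{CY}. Recurrence is used for shadowing as in \cite{GT,GLS}, and bump functions are replaced by analytic ones as in \cite{BT,GT}. The closest earlier result is that of Clarke and Turaev \cite{CT}, who use an invariant cylinder of a map close to the identity to find orbits of \emph{inner} convex billiards which approach the boundary.

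Three features of the outer billiard shape the proof.
\begin{enumerate}
\item The flow at infinity is convex and even. This provides an elliptic periodic orbit, and hence a transverse homoclinic orbit for an open and dense set of bodies (Section~\ref{sec:system}).
\item The scattering map is not single-valued on the invariant cylinder. It is defined on the universal cover, where it commutes with the inner map (Section~\ref{sec:inner}).
\item A deformation of the body changes the map along whole rays, so it cannot be localized in the action. We localize it instead in a sector thinner than one step of the map, and treat one dyadic range of distances at a time (Section~\ref{sec:diffusion}).
\end{enumerate}
In Section~\ref{sec:time} we show that $|T^kx|=\mathcal O(k^\delta)$ for every $\delta>0$. Thus the instability is invisible at every finite order of the expansion at infinity.

\section{The system}\label{sec:system}

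From now on $n\ge2$. The Hamiltonian field of $G$ is $X_G=-J\nabla G$, so that $\omega(X_G,\cdot)=dG$.

\subsection{The map far from the body}

Denote by $M_G:z\mapsto z'$ the implicit midpoint map,
\[
z'-z=X_G(\bar z),\qquad \bar z=(z+z')/2 .
\]
Suppose that $G$, $z$ and $z'$ depend on a parameter $t$. Let $\xi,\xi'$ be the $t$-derivatives of $z,z'$, and let $\eta'=DM_G\,\eta$. Bars denote averages. Since $DX_G$ is infinitesimally symplectic,
\begin{equation}\label{eq:var}
\omega(\xi',\eta')-\omega(\xi,\eta)=\omega(\xi'-\xi,\bar\eta)+\omega(\bar\xi,\eta'-\eta)=d(\partial_tG)(\bar z)\,\bar\eta .
\end{equation}
In particular $M_G$ is symplectic. Conversely, on a simply connected region every symplectic map $C^1$-close to the identity is of the form $M_G$.

Let $h$ be the support function of $K$, and put
\[
H_\pm(z)=2h(\pm Jz),\qquad H=H_++H_- .
\]
These functions are positively homogeneous of degree one.

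\begin{lemma}\label{lem:mid}
For $R>0$ one has $F_R(z):=R^{-1}T^2(Rz)=M_{H_-/R}\circ M_{H_+/R}(z)$.
\end{lemma}

\begin{proof}
Write $m-x=Jv$. Then $m=\nabla h(v)$, $x=\nabla h(v)-Jv$ and $Tx=\nabla h(v)+Jv$. The midpoint of $x$ and $x'=-Tx$ is $\bar z=-Jv$, and $x'-x=-2\nabla h(J\bar z)=X_{H_+}(\bar z)$. Hence $-T=M_{H_+}$. Conjugation by $-1$ turns $M_{H_+}$ into $M_{H_-}$, so $T^2=M_{H_-}\circ M_{H_+}$. The fields $X_{H_\pm}$ are homogeneous of degree zero, which gives the rescaled formula.
\end{proof}

So $F_R$ is an approximation, with step $1/R$, of the flow $\Phi^t$ of $H$. We call $\Phi^t$ the \emph{flow at infinity}. It satisfies
\begin{equation}\label{eq:scal}
\Phi^t(Iz)=I\,\Phi^{t/I}(z),\qquad I>0 .
\end{equation}
Up to a rotation and a dilation, $\Sigma=\{H=1\}$ bounds the polar of $K-K$. It is therefore the boundary of a centrally symmetric body. Any small even perturbation of $H$ is obtained from an even perturbation of $h$.

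\subsection{Homoclinic orbits of the flow at infinity}

Let $\mathcal U$ be the set of bodies for which $\Phi^t|_\Sigma$ has a hyperbolic periodic orbit with a transverse homoclinic orbit. This set is open.

\begin{proposition}\label{prop:U}
Every body can be moved into $\mathcal U$ by an arbitrarily $C^\infty$-small even perturbation of its support function.
\end{proposition}

\begin{proof}
We work on $\Sigma/\{\pm1\}$. The orbits depend only on the hypersurface. In a symplectic flow box $(t,E,q,p)$, replacing $\{E=0\}$ by $\{E=-k(t,q,p)\}$ composes a Poincar\'e map with the time-one map of $k$. Thus every small, compactly supported Hamiltonian perturbation of a Poincar\'e map can be realized.

Generically all closed orbits are non-degenerate \cite{Ro}. There are then finitely many below any given period, and local perturbations make the eigenvalues of their Poincar\'e maps simple. So we may assume that all closed orbits have simple eigenvalues.

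By a theorem of Dell'Antonio, D'Onofrio and Ekeland \cite{DDE}, the boundary of a centrally symmetric body carries a closed orbit with all its Floquet multipliers on the unit circle. Let $P$ be its Poincar\'e map. The rest is a classical construction, compare \cite{Ze,Ne}.

A small perturbation makes the eigenvalues of $P$ non-resonant and its torsion non-degenerate. In suitable symplectic coordinates $P$ is then an integrable map plus a flat remainder. Cutting off the remainder near the origin is again a small perturbation. Locally we now have
\[
P(\vartheta,A)=(\vartheta+\nabla k(A),A),\qquad \det D^2k\neq0 .
\]
Choose an $(n-1)$-torus $A=A_*$ with $\alpha=\nabla k(A_*)\in2\pi\mathbb Q^{n-1}$. Perturb $k$, keeping $\alpha$, so that $D^2k(A_*)$ is rational. Take independent integer vectors $m_1,\dots,m_{n-1}$ which are orthogonal for $D^2k(A_*)$ and satisfy $m_i\cdot\alpha\in2\pi\Z$. Near the torus, replace $P$ by the rotation by $\alpha$ composed with the time-one map of
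\[
k(A)-\alpha\cdot A+\delta\sum_i\cos(m_i\cdot\vartheta).
\]
These two maps commute, and the rotation has finite order.

Rescale $A-A_*$ by $\sqrt\delta$. As $\delta\to0$ this Hamiltonian becomes a finite cover of a product of pendula in the angles $m_i\cdot\vartheta$. The separatrix of the first pendulum, with the others at their saddles, is transverse in its energy level, so it persists for small $\delta$. The perturbed $P$ therefore has a heteroclinic cycle of hyperbolic periodic points. Local perturbations make its connections transverse. The cycle lifts to a transverse cycle on $\Sigma$, and the inclination lemma gives a transverse homoclinic orbit.
\end{proof}

For Theorem~\ref{thm:analytic} we follow Arnold in using perturbations which leave a plane untouched. Let $\Pi=\C\times\{0\}$. Let $\mathcal B$ be the Banach space of even functions, real on $\R^{2n}$, holomorphic and bounded in the ball of radius $\rho$, which vanish on $\Pi$ together with their gradient. A small $Q\in\mathcal B$ defines a body through $H_\pm=2|z|(1+Q(z/|z|))$.

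Let $w$ denote the real coordinates normal to $\Pi$. A smooth even function on the sphere which vanishes to second order on $\Pi$ can be written as $\sum w_aw_b\,q_{ab}$ with smooth $q_{ab}$. It is therefore a $C^\infty$ limit of polynomials in $\mathcal B$.

\begin{proposition}\label{prop:ball}
There are arbitrarily small $Q\in\mathcal B$ for which $\Sigma\cap\Pi$ is a hyperbolic periodic orbit with a transverse homoclinic orbit.
\end{proposition}

\begin{proof}
Take a smooth function on $\C P^{n-1}$ which, in a Darboux chart centred at the point $\Pi$, equals
\[
\tfrac12(p_1^2-q_1^2)+Cq_1^3+\sum_{j\ge2}p_jq_j,\qquad C\text{ large}.
\]
It has a hyperbolic equilibrium with a homoclinic loop which is transverse in the energy level. This property is open. By approximation and averaging over $z\mapsto e^{i\vartheta}z$, it is shared by a circle-invariant polynomial $Q_0\in\mathcal B$.

For $Q=\delta Q_0$, the flow on $\Sigma$ projects to a reparameterization of the flow of $Q_0$. Hence $\Sigma\cap\Pi$ is hyperbolic, and its invariant manifolds meet cleanly along a circle of homoclinic orbits $\gamma_\vartheta=e^{i\vartheta}\gamma_0$, on which $|z|$ is constant. By Poincar\'e--Melnikov theory, $\delta Q_0+\mu Q_1$ has a transverse homoclinic orbit for small $\mu\ne0$ provided that
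\[
\vartheta\longmapsto\int_{\R}Q_1\big(\gamma_\vartheta(t)/|\gamma_\vartheta(t)|\big)\,dt
\]
has a non-degenerate critical point. A suitable even bump function, vanishing near $\Pi$, makes this potential equal to $\cos2\vartheta$. We take for $Q_1\in\mathcal B$ a polynomial close to that bump, and choose $\mu$ last.
\end{proof}

\section{The inner and the outer dynamics}\label{sec:inner}

We treat two cases together.
\begin{itemize}
\item \emph{Smooth case}: $\mathcal W$ is a small neighbourhood of a body in $\mathcal U$.
\item \emph{Analytic case}: $\mathcal W$ is a small ball of $\mathcal B$ around a function given by Proposition~\ref{prop:ball}.
\end{itemize}
Every body in $\mathcal W$ has a hyperbolic periodic orbit $\lambda$ and a transverse homoclinic orbit $\gamma$ on $\Sigma$, depending continuously on the body. Fix a finite $r$ which suffices for the KAM theorem, and take $\mathcal W$ bounded in $C^{r+6}$. From now on $R$ is a large integer, and $o(1)$ refers to $R\to\infty$, uniformly on $\mathcal W$.

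It is convenient to close up the dynamics at scale $R$. The shell $\{1/10\le H\le10\}$ is simply connected. On it we write $F_R=M_{G_1}$ and $\Phi^{1/R}=M_{G_0}$, with $G_1=G_0$ at $\lambda(0)$. By Lemma~\ref{lem:mid}, $G_1-G_0=\mathcal O(R^{-2})$ in $C^{r+3}$. Let $\chi$ be supported in $(1/9,9)$ and equal to $1$ on $[1/8,8]$, and set
\[
F=M_{G_0+\chi(H)(G_1-G_0)} .
\]
This is a symplectic diffeomorphism of the shell. It equals $\Phi^{1/R}$ near the boundary, and it equals $F_R$ on a neighbourhood of the closure of
\[
\mathcal V=\{1/4<H<4\}.
\]
Orbits of $F$ inside $\mathcal V$ are thus rescaled orbits of $T^2$. Since $F=\Phi^{1/R}+\mathcal O(R^{-2})$, Gronwall's inequality, applied also to the variational equations, gives
\begin{equation}\label{eq:conv}
F^R=\Phi^1+o(1)\quad\text{in }C^{r+1}.
\end{equation}

\subsection{Inner map}

By \eqref{eq:scal}, the annulus $\Lambda_0=\{I\lambda(\varphi):1/10\le I\le10\}$ is invariant under $\Phi^t$, with
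\[
\dot\varphi=1/I,\qquad\dot I=0 .
\]
It is symplectic. It is normally hyperbolic to every order, since the tangential derivative grows only linearly. The perturbation \eqref{eq:conv} vanishes near the boundary, so the persistence theorem \cite{Fe,HPS} gives the following.
\begin{itemize}
\item The maximal invariant set of $F^R$ in a fixed neighbourhood of $\Lambda_0$ is a symplectic annulus $\Lambda$, which is $o(1)$-close to $\Lambda_0$ in $C^r$. We keep the coordinates $(\varphi,I)$ on it.
\item The manifolds $W^{s,u}(\Lambda)$ are foliated by $(n-1)$-dimensional fibres $W^{s,u}(x)$, $x\in\Lambda$. On compact pieces these foliations are $o(1)$-close in $C^2$ to the unperturbed ones. They depend continuously on the body, and in a $C^2$ way on parameters.
\item There is a fixed $\kappa<1$ such that $z\in W^s(x)$ if and only if $|F^{Rj}z-F^{Rj}x|=\mathcal O(\kappa^j)$, and in that case the distance is even $\mathcal O(\kappa^{2j})$.
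\end{itemize}
The map $F$ commutes with $F^R$ and is close to the identity. It therefore preserves $\Lambda$ and permutes the fibres. The \emph{inner map} is $f=F|_\Lambda$, and we put $g=f^R$.

Fix a small $\delta_0>0$. Let $W^s_\loc(x)$ consist of the points of $W^s(x)$ whose forward orbit stays at distance less than $\delta_0$ from that of $x$. We use the inclination lemma \cite{Sa,GLS} in backward time, in the following form.

\begin{itemize}
\item[(IL)] Let $D$ be an $(n-1)$-disc transverse to $W^u(\Lambda)$ at $z\in W^u(x)$, and let $\epsilon>0$. For large $j$, every point of $W^s_\loc(g^{-j}x)$ is $\epsilon$-close to a point of $F^{-Rj}(D)$ whose first $Rj$ iterates stay within $2\delta_0$ of those of $F^{-Rj}z$.
\end{itemize}

The map $g$ preserves area and is $C^r$-close to the twist map $(\varphi+1/I,I)$. By an \emph{invariant circle} we mean an essential simple closed curve invariant under $f$. It is \emph{minimal} if all its orbits are dense in it. Rotation numbers refer to $g$. We need three classical facts.
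\begin{itemize}
\item[(T1)] (Birkhoff, see \cite[Ch.~I]{He}.) Invariant circles are graphs $I=u(\varphi)$ with a uniform Lipschitz constant $L$. If an open invariant annulus contains one boundary component of $\Lambda$ and stays away from the other, its frontier is such a graph.
\item[(T2)] (Aubry--Mather theory, see \cite{Ba}.) For each irrational rotation number, $g$ has at most one invariant circle. The circles with a given rational rotation number meet each vertical in at most two points altogether. They are therefore contained in two $L$-Lipschitz graphs, namely their upper and lower envelopes.
\item[(T3)] (KAM, see \cite{Po}.) All of $\Lambda$ but a set of area $o(1)$ is filled by graphs, $o(1)$-close to horizontal ones, on which $g$ is conjugate to an irrational rotation.
\end{itemize}
We call the graphs in (T3) \emph{KAM circles}. As $f$ commutes with $g$, (T2) shows that they are minimal invariant circles of $f$. We fix two invariant annuli $\mathcal A\subset\mathcal A'$ bounded by KAM circles. These lie near $I=1/2$ and $I=3$ for $\mathcal A$, and near $I=2/5$ and $I=7/2$ for $\mathcal A'$.

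\subsection{Scattering map: reduced Poincar\'e function and highways}

\subsubsection{The scattering map}

A tilde denotes the preimage in the universal cover $\wt\Lambda$. We still write $f$ for the lift close to the identity. It increases $\varphi$ by $(1+o(1))/(RI)$.

Parameterize $\gamma$ so that $\gamma(\varphi)$ is asymptotic to $\lambda(\varphi)$ in the past and to $\lambda(\varphi+\Delta)$ in the future. The manifolds $W^u(\Lambda_0)$ and $W^s(\Lambda_0)$ meet transversally along the surface $\{I\gamma(\varphi)\}$. This surface projects to $\Lambda_0$ by a local diffeomorphism along either family of fibres.

These properties persist on compact pieces. So each $x=(\varphi,I)\in\wt\Lambda$ with $|\varphi|\le1$ determines a homoclinic point $z(x)\in W^u(x)\cap W^s(Sx)$, where
\begin{equation}\label{eq:S}
z(x)=I\gamma(\varphi)+o(1),\qquad S(x)=(\varphi+\Delta,I)+o(1)\qquad\text{in }C^1 .
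\end{equation}
Moreover, the fibre $W^s(Sx)$ is transverse to $W^u(\Lambda)$ at $z(x)$. The \emph{scattering map} $S$ preserves area \cite{DLS08}.

Local uniqueness gives $z(fx)=F(z(x))$ and $Sf=fS$. We use these relations to extend $z$ and $S$ to all of $\wt\Lambda$. The extension need not commute with deck transformations.

We have $S(\wt{\mathcal A})\subset\operatorname{int}\wt{\mathcal A}'$. For $x\in\wt{\mathcal A}$, the orbit of $z(x)$ follows the flow for a bounded time, and otherwise lies on local fibres over $\mathcal A'$. It therefore stays in $\{1/3<H<11/3\}$. We take $\delta_0$ so small that the $2\delta_0$-neighbourhood of this set lies in $\mathcal V$.

\begin{lemma}\label{lem:area}
If $\Gamma$ is an invariant circle, then $S\wt\Gamma$ meets $\wt\Gamma$. If in addition $S\wt\Gamma$ lies weakly on one side of $\wt\Gamma$, then $S\wt\Gamma=\wt\Gamma$.
\end{lemma}

\begin{proof}
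The quotient $\wt\Lambda/f$ is a compact annulus. The map $S$ induces on it an area-preserving covering of degree one, that is, a diffeomorphism. It preserves both boundary components, since $F=\Phi^{1/R}$ near them. The line $\wt\Gamma$ projects to an essential circle, and the region below this circle has the same area as its image. Both claims follow.
\end{proof}

\subsubsection{The reduced Poincar\'e function}

We deform the body by replacing $H_\pm$ with $H_\pm+tB$, where $B$ is even and homogeneous of degree one. In the smooth case we call $B$ \emph{admissible} if it vanishes on a fixed neighbourhood of $\Lambda_0$. In the analytic case we call it admissible if it vanishes to second order on $\Pi$.

Admissible deformations change neither $\Lambda$ nor $f$. In the smooth case, $F$ itself is unchanged near $\Lambda_0$. In the analytic case the functions $H_\pm$, and hence the generating function of $F$, have the same gradients along $\Pi$ as for the ball. So $\Lambda=\Lambda_0$, and $f$ is the inner map of the ball.

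Let $z_j(x)$, $j\in\Z$, be the orbit of $z(x)$ under the alternating half steps $M_{H_+/R}$ and $M_{H_-/R}$. Put $\bar z_j=(z_j+z_{j+1})/2$. The \emph{reduced Poincar\'e function} of $B$ is
\begin{equation}\label{eq:L}
\mathcal L_B(x)=\frac1R\sum_{j\in\Z}B(\bar z_j(x)),\qquad x\in\wt{\mathcal A}.
\end{equation}
The series converges in $C^1$, because the normal contraction dominates the growth of $Df^j$. For the same reason, when $R$ is fixed, $\mathcal L_B$ depends continuously in $C^1$ on the admissible function $B\in C^2$, uniformly on compact sets. The next lemma is the form taken here by the general formula of \cite{DLS08}.

\begin{lemma}\label{lem:mel}
Let $S_t$ be the scattering map of the deformed body. At $t=0$,
\[
\omega\big(\partial_tS_t(x),DS(x)\eta\big)=d\mathcal L_B(x)\,\eta,\qquad x\in\wt{\mathcal A},\quad\eta\in T_x\wt\Lambda .
\]
\end{lemma}

\begin{proof}
Let $\xi_j=\partial_tz_j(x)$ and $\eta_j=Dz_j(x)\eta$. Summing \eqref{eq:var} gives
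\[
d\mathcal L_B(x)\eta=\lim_{j\to\infty}\big[\omega(\xi_{2j},\eta_{2j})-\omega(\xi_{-2j},\eta_{-2j})\big].
\]
The points $z_{-2j}$ and $z_{2j}$ approach $f^{-j}x$ and $f^jS_tx$, together with their derivatives in $(x,t)$. They do so at an exponential rate which dominates the growth of $Df^{\pm j}$. Now $f$ is symplectic and independent of $t$. So the second term tends to zero, and the first tends to $\omega(\partial_tS_tx,DS\,\eta)$.
\end{proof}

Thus $\partial_tS_t$ is the image under $DS$ of the Hamiltonian field of $\mathcal L_B$.

\subsubsection{The highways}

We call a curve \emph{steep} if it is a graph over the $I$-axis whose tangent vectors satisfy $|dI|>2L|d\varphi|$.

\begin{lemma}\label{lem:high}
For all large $R$ there are admissible functions $B_1,B_2,B_3$ and curves $\ell_1,\ell_2,\ell_3$ crossing $\wt{\mathcal A}$ such that:
\begin{itemize}
\item[a)] $\ell_i$ and $S(\ell_i)$ are steep;
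\item[b)] $\mathcal L_{B_i}=0$ and $d\mathcal L_{B_i}\neq0$ on $\ell_i$;
\item[c)] $\mathcal L_{B_j}$ vanishes near $\ell_i$ for $j\ne i$.
\end{itemize}
\end{lemma}

In the language of \cite{DS}, $\ell_i$ is a highway of $\mathcal L_{B_i}$.

\begin{proof}
The orbit $-\gamma$ differs from $\gamma$, since otherwise $\gamma$ would be periodic. Hence a thin cone $\mathcal C$ around $\gamma(0)$ meets the closure of $\gamma\cup(-\gamma)$ only in a short arc of $\gamma$. On $\mathcal C$ choose a function $s$, homogeneous of degree zero, with $s(\gamma(\varphi))=\varphi$. Choose also a cut-off $\beta$ of degree zero, supported in $\mathcal C$ and equal to $1$ near $\gamma(0)$. None of these choices depends on $R$.

For large $R$ and $x\in\wt{\mathcal A}$, the sequence $\bar z_j(x)$ avoids $-\mathcal C$, and meets $\mathcal C$ only while it passes along that arc. Moreover
\[
\bar z_{j+1}-\bar z_j=\frac1{2R}X_H(\bar z_j)+\mathcal O(R^{-2}),
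\]
so during this passage $s$ increases by at least $1/(8R)$ at each half step. At most one midpoint therefore lies in the sector $\{|s|<1/(20R)\}$.

Take distinct points $s_1,s_2,s_3$ of the interval $|s|<1/(20R)$. Take functions $b_i$ with disjoint supports in this interval and $b_i(s)=s-s_i$ near $s_i$. Define $B_i=|z|\,\beta\,b_i(s)$ on $\mathcal C$, extend it evenly to $-\mathcal C$, and set it to zero elsewhere.

By \eqref{eq:S}, $\sigma(x):=s(\bar z_0(x))=\varphi+o(1)$ in $C^1$ for small $|\varphi|$. So $\ell_i=\{\sigma=s_i\}$ and its image under $S$ are steep. Near $\ell_i$ only the term of index $0$ survives in \eqref{eq:L}. There $\mathcal L_{B_i}=R^{-1}|\bar z_0|\,(\sigma-s_i)$, and the other two functions vanish.
\end{proof}

We fix $R_0$ so that everything in this section holds for all $R\ge R_0$ and all bodies in $\mathcal W$.

\section{Arnold diffusion}\label{sec:diffusion}

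\begin{definition}
A \emph{barrier at scale $R$} is an invariant circle $\Gamma\subset\{9/10\le H\le21/10\}$ such that $S\wt\Gamma=\wt\Gamma$.
\end{definition}

We first remove the barriers, and then show that nothing else stops the diffusion.

\subsection{A geometrical proposition: the absence of barriers}

\begin{proposition}\label{prop:barrier}
For each $R\ge R_0$, the bodies with no barrier at scale $R$ form an open and dense subset of $\mathcal W$.
\end{proposition}

\begin{proof}
The objects $\Lambda,f,S$ depend continuously on the body, and barriers are $L$-Lipschitz graphs. By the Arzel\`a--Ascoli theorem, having a barrier is a closed condition.

For density, fix a body in $\mathcal W$ and deform it by $t_1B_1+t_2B_2+t_3B_3$, with the $B_i$ of Lemma~\ref{lem:high} and $t\in\R^3$ small. Let $x\in\ell_i$. By Lemmas~\ref{lem:mel} and~\ref{lem:high}, at $t=0$ the vector $\partial_{t_i}S_t(x)$ is non-zero and tangent to $S(\ell_i)$, while $\partial_{t_j}S_t(x)=0$ for $j\neq i$.

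For an $L$-Lipschitz function $u$ put $d_u(\varphi,I)=I-u(\varphi)$. Since $S(\ell_i)$ is steep, there is $c>0$, independent of $u$, such that for all small $t,t'$
\begin{equation}\label{eq:sep}
|d_u(S_tx)-d_u(S_{t'}x)|\ge c\,|t-t'|_\infty
\qquad\text{if } x\in\ell_i\text{ and }|t_i-t_i'|=|t-t'|_\infty .
\end{equation}
Inequality \eqref{eq:sep} survives a $C^1$-small change of the functions $\mathcal L_{B_i}$. In the analytic case we may therefore replace each $B_i$ by $|z|Q_i(z/|z|)$ with a polynomial $Q_i\in\mathcal B$. In both cases the deformed bodies lie in $\mathcal W$ for small $t$.

Call $t$ \emph{bad} if the corresponding body has a barrier. The family of invariant circles does not depend on $t$. The lift of a barrier meets each $\ell_i$ in exactly one point $x_i$. We show that the bad set has measure zero.

\emph{Rational rotation numbers.} Fix one, and consider the two graphs given by (T2). For a barrier with this rotation number, record for $i=1,2,3$ which graph contains $x_i$ and which contains $S_tx_i$. Suppose that two bad parameters $t,t'$ have the same record. Then they have the same points $x_i$, and $S_tx_i$, $S_{t'}x_i$ lie on one $L$-Lipschitz graph. By \eqref{eq:sep}, $t=t'$. So rational barriers account for only countably many parameters.

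\emph{Irrational rotation numbers.} Let $t,t'$ have such barriers, with graphs $u,u'$ and intersection points $x_i,x_i'$. Steepness gives $|x_i-x_i'|\le C\|u-u'\|_\infty$. Since $d_u(S_tx_i)=0$ and $d_{u'}(S_{t'}x_i')=0$, inequality \eqref{eq:sep} gives
\[
|t-t'|\le C\|u-u'\|_\infty .
\]
By (T2) the two circles are equal or disjoint. So $u-u'$ has constant sign and is $2L$-Lipschitz, and therefore
\[
|t-t'|^2\le C\|u-u'\|_\infty^2\le C'\Big|\int u\,d\varphi-\int u'\,d\varphi\Big| .
\]
These bad parameters thus form a $\frac12$-H\"older image of a subset of $\R$. Such a set has Hausdorff dimension at most $2$, and so has measure zero in $\R^3$.

Hence there are arbitrarily small $t$ which are not bad.
\end{proof}

\subsection{Results about global instability}

\subsubsection{Diffusion across one scale}

\begin{proposition}\label{prop:cross}
Suppose that there is no barrier at scale $R$, and let $\{e_0,e_1\}=\{1,2\}$. Let $\Gamma_0\subset\{|H-e_0|<1/20\}$ be a minimal invariant circle, and let $O\subset\mathcal V$ be an open set which meets $W^s_\loc(\Gamma_0)$. Then there are a minimal invariant circle $\Gamma_1\subset\{|H-e_1|<1/40\}$ and an orbit segment in $\mathcal V$ from $O$ to $W^s_\loc(\Gamma_1)$.
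\end{proposition}

\begin{proof}
We treat $e_0=1$. For $e_0=2$, exchange ``above'' and ``below''. Let $O^+$ be the open set of endpoints of orbit segments in $\mathcal V$ which start in $O$, and put
\[
X=\{x\in\operatorname{int}\mathcal A':\ W^s_\loc(x)\cap O^+\neq\emptyset\}.
\]
This set is open, it meets $\Gamma_0$, and $f(X)\subset X$. As $f$ preserves area, $f(X)=X$ up to a null set.

Let $Y$ be the set of points having a neighbourhood in which $X$ has full measure. Then $Y$ is open, $X\subset Y$, $f(Y)=Y$, and $Y\setminus X$ is null. The set $Y$ contains every minimal circle which it meets. In particular $\Gamma_0\subset Y$.

\emph{Step 1: $S(\wt Y\cap\operatorname{int}\wt{\mathcal A})\subset\wt Y$.}
Let $x\in\wt X\cap\wt{\mathcal A}$ project to a point which is recurrent for $g^{-1}$. By Poincar\'e's theorem this holds for almost every $x$. Take a small disc $D\subset W^s(Sx)$ around $z(x)$. It is transverse to $W^u(\Lambda)$.

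Choose $p\in W^s_\loc(x)\cap O^+$, and a sequence of $j\to\infty$ along which $g^{-j}x\to x$ in $\Lambda$. The sets $W^s_\loc(g^{-j}x)$ contain points tending to $p$. By (IL), some point of $O^+$ reaches $D$ without leaving $\mathcal V$. Its further iterates stay in $\mathcal V$ and enter $W^s_\loc(f^mSx)$ for some $m$. Thus $Sx\in\bigcup_{m\ge0}f^{-m}\wt X$, and this union equals $\wt X$ up to a null set. The claim follows because $S$ is a diffeomorphism.

\emph{Step 2: $Y$ reaches the level $2$.}
By (T3) there is a KAM circle $\Gamma_*\subset\{|H-2|<1/80\}$ every neighbourhood of which meets the union of the KAM circles in positive measure. Suppose that $Y\cap\Gamma_*=\emptyset$.

Add to $Y$ the region below $\Gamma_0$, and let $Y_0$ be the connected component of the resulting open set which contains $\Gamma_0$. It is invariant and lies below $\Gamma_*$. Fill its holes, that is, add all components of its complement except the one containing the top of $\Lambda$. By (T1), the filled set is the region below an invariant circle $\Gamma\subset\partial Y_0$. This circle lies between $\Gamma_0$ and $\Gamma_*$.

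Let $Z$ be the part of $\wt Y_0$ on or above $\wt\Gamma_0$. It is connected, it is contained in $\wt Y\cap\operatorname{int}\wt{\mathcal A}$, and its closure contains $\wt\Gamma$. By Step 1, $S(Z)$ is a connected subset of $\wt Y$. By Lemma~\ref{lem:area} it meets $\wt\Gamma_0$. Therefore $S(Z)\subset\wt Y_0$, and $S\wt\Gamma$ lies on or below $\wt\Gamma$. By Lemma~\ref{lem:area} again, $\Gamma$ is a barrier. This is a contradiction.

So $Y$ meets $\Gamma_*$, and hence contains a neighbourhood of it. Since $Y\setminus X$ is null, $X$ meets a KAM circle $\Gamma_1$ near $\Gamma_*$.
\end{proof}

\subsubsection{The general diffusion}

Put $R_k=2^kR_0$.

\begin{theorem}\label{thm:itin}
Suppose that a body in $\mathcal W$ has no barrier at any of the scales $R_k$. Let $k_0,k_1,\dots$ be non-negative integers with $|k_{i+1}-k_i|=1$. Then there are a point $x$ and times $0=j_0<j_1<\cdots$ such that
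\[
R_{k_i}/8<H(T^{2j}x)<4R_{k_i}\qquad\text{for } j_i\le j\le j_{i+1}.
\]
\end{theorem}

\begin{proof}
We undo the rescalings, so that the cylinders of all scales lie in the same space. A \emph{station of level $k$} is a minimal invariant circle in $\{|H/R_k-1|<1/40\}$ which belongs to the cylinder of scale $R_k$ or, for $k\ge1$, to that of scale $R_{k-1}$.

A station is invariant under $T^2$, and after rescaling it is $o(1)$-close to the cone over $\lambda$. By maximality it belongs to both cylinders. It is essential in both, being homotopic to $\lambda$ near the cone. Its stable fibres also agree near it in the two descriptions. Indeed, changing scale doubles or halves the unit of time, and the fibres are characterized by either of the rates $\kappa$ and $\kappa^2$. So a point on the local stable manifold of a station at one scale lies, after some further iterates, on its local stable manifold at the other scale.

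Start with a station of level $k_0$, which exists by (T3), and a small ball $O_0$ centred on it. Suppose that $O_i$ and $j_i$ have been constructed, and that $T^{2j_i}O_i$ is a small open set meeting the local stable manifold of a station of level $k_i$, at both scales. Apply Proposition~\ref{prop:cross} at the scale $R=R_{\min(k_i,k_{i+1})}$. It gives a point of $O_i$ whose orbit stays in $R\,\mathcal V$ from time $j_i$ until a time $j_{i+1}>j_i$, when it lies on the local stable manifold of a station of level $k_{i+1}$. Increasing $j_{i+1}$, we may assume that this holds at both scales.

Let $O_{i+1}$ be a small ball around that point, with closure in $O_i$, all of whose orbits stay in $R\,\mathcal V$ during the same times. Any point of $\bigcap_i\overline{O_i}$ has the required property.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:analytic}]
By Proposition~\ref{prop:barrier}, the hypothesis of Theorem~\ref{thm:itin} holds on a residual subset of $\mathcal W$. The function $H$ is comparable to the norm, and $|Tx+x|$ is bounded. So the sequence $k_i=i$ gives an escaping orbit. An unbounded sequence which returns to $0$ infinitely often gives an oscillatory one.

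In the smooth case, countably many neighbourhoods $\mathcal W$ cover $\mathcal U$, which is open and dense by Proposition~\ref{prop:U}. This proves Theorem~\ref{thm:main}. All the perturbations used were even, so the proof also applies within the centrally symmetric bodies. In the analytic case, $\mathcal W$ can be taken arbitrarily close to $0\in\mathcal B$ by Proposition~\ref{prop:ball}. Baire's theorem in $\mathcal B$ then proves Theorem~\ref{thm:analytic}.
\end{proof}

\section{The time of diffusion}\label{sec:time}

The proof above uses recurrence and gives no lower bound on the speed. In the other direction, smoothness improves the bound $\mathcal O(\sqrt k)$ of \cite{ACT}.

\begin{theorem}
For every body and every $\delta>0$ there is $C$ such that
\[
|T^kx|\le C\,(|x|+k^\delta)\qquad\text{for all } x\notin K,\ k\ge1 .
\]
\end{theorem}

\begin{proof}
The maps $\Psi_\epsilon=M_{\epsilon H_-}\circ M_{\epsilon H_+}$ form a symplectic one-step method for $H$ on the simply connected set $\R^{2n}\setminus\{0\}$. By backward error analysis \cite[Ch.~IX]{HLW}, there are smooth functions $H_1,H_2,\dots$, unique up to constants, with the following property. For each $m$, the map $\Psi_\epsilon$ differs on compact sets by $\mathcal O(\epsilon^{m+2})$ from the time-$\epsilon$ map of $H+\epsilon H_1+\dots+\epsilon^mH_m$.

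Since $\Psi_{c\epsilon}(cz)=c\,\Psi_\epsilon(z)$, the field $X_{H_j}$ is homogeneous of degree $-j$. Hence $E=H+H_1+\dots+H_m$ is comparable to $|z|$ and has bounded gradient near infinity. By the same scaling, $T^2=\Psi_1$ differs from the time-one map of $E$ by $\mathcal O(|z|^{-m-1})$. Therefore
\[
E(T^2z)-E(z)=\mathcal O(|z|^{-m-1}).
\]
Outside a fixed ball, $E^{m+2}$ thus increases by at most a constant at each iterate of $T^2$. This gives $|T^kx|\le C(|x|+k^{1/(m+2)})$, and $m$ is arbitrary.
\end{proof}

\end{document}
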